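\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainagain}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\RG}{R\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\cO}{\mathcal O}
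\newcommand{\cH}{\mathcal H}

\title{Local acyclicity is universal for morphisms of Noetherian schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M.~Artin asked whether local acyclicity in \'etale cohomology is preserved by base change. Gabber proved that it is for morphisms of finite type between Noetherian schemes. We prove that it is for arbitrary morphisms between locally Noetherian schemes, with constructible coefficients of invertible order. No excellence is assumed, and the result holds in each range of degrees separately. We also show that the answer becomes negative if the Noetherian hypothesis is dropped on either the source or the base. The main tool is a Bertini theorem for \'etale local cohomology over an arbitrary strictly Henselian Noetherian local ring.
\end{abstract}

\tableofcontents

\section{Introduction}

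A morphism of schemes $f\colon X\to S$ can be studied near a geometric point $x$ of $X$ through its \emph{Milnor fibres}: the geometric fibres of the induced map $X_{(x)}\to S_{(s)}$ of strict localizations. The morphism is \emph{locally acyclic} if all of these have the cohomology of a point. More generally, a pair $(f,K)$, with $K$ a complex of \'etale sheaves on $X$, is locally acyclic if the cohomology of $K$ on every Milnor fibre at $x$ is the stalk $K_x$ \cite[Exp.~XV]{SGA4}, \cite[D\'ef.~2.12]{Del77}.

Most applications, starting with the smooth base change theorem, need this property to hold after every base change $S'\to S$. One then says that $(f,K)$ is \emph{universally} locally acyclic. This is a priori a stronger condition, since a base change as simple as a blow-up creates new Milnor fibres. The question whether the two conditions agree is due to M.~Artin. Gabber answered it positively for constructible complexes when $S$ is Noetherian and $f$ is \emph{of finite type} \cite[Introduction and Cor.~6.6]{LZ19}.

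The definitions, however, involve no finiteness condition on $f$, and many natural morphisms satisfy none. A homomorphism between complete Noetherian local rings is a typical example. For such morphisms the question was, to our knowledge, open. It cannot simply be reduced to the finite type case by writing $X$ as a limit, because the terms of the limit need not be locally acyclic. Moreover, on a general Noetherian scheme even the direct image under an open immersion may fail to preserve constructibility \cite[Exp.~XIX]{ILO14}.

Our main result settles the question for all morphisms of locally Noetherian schemes. It also applies to \emph{local $m$-acyclicity}, where the map from the stalk to the cohomology of a Milnor fibre is only required to be bijective in degrees at most $m$ and injective in degree $m+1$.

\begin{theorem}\label{thm:main}
Let $f\colon X\to S$ be a morphism of locally Noetherian schemes, let $n$ be invertible on $S$, let $K\in D^b_c(X,\Z/n)$, and let $m\in\Z$. If $(f,K)$ is locally $m$-acyclic, then it remains so after every base change $S'\to S$. In particular, if $(f,K)$ is locally acyclic, then it is universally locally acyclic.
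\end{theorem}

For arbitrary schemes the answer is negative, and both Noetherian hypotheses are needed, already for constant coefficients.

\begin{theorem}\label{thm:counter}
Let $k$ be an algebraically closed field. In each of the following cases, there is a morphism of affine $k$-schemes $f\colon X\to S$ such that $(f,\Z/n)$ is locally acyclic for every $n$ invertible in $k$:
\begin{enumerate}
\item $X$ is the spectrum of a discrete valuation ring, and some base change of $f$ has an empty Milnor fibre;
\item $S=\Spec k[[y,z]]$, and the base change of $f$ to the blow-up of the closed point has a disconnected Milnor fibre.
\end{enumerate}
\end{theorem}

To prove Theorem~\ref{thm:main} it suffices to treat the base change $\PP^1_S\to S$. The difficulty lies at the generic points of the fibres of $\PP^1_X\to X$, where the coordinate is transcendental and the hypothesis says nothing directly. We regard such a point as a limit, along a filter, of sections of $\PP^1_S\to S$. Along each section we are back on $X$, where the hypothesis applies. What can be transferred to the limit is local cohomology. Unlike the cohomology of Milnor fibres, it is unchanged by completion, and this is why excellence is not needed. The transfer is provided by a Bertini theorem (Theorem~\ref{thm:bertini}): after extracting enough $p$-power roots of the coordinate, local cohomology commutes with restriction to almost all sections, in any given range of degrees.

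\paragraph{Related work.}
Deligne proved that universal local acyclicity is automatic over a field \cite[Cor.~2.16]{Del77}. The closest result to ours is Gabber's theorem quoted above, presented by Lu and Zheng in \cite[\S6]{LZ19}. It belongs to the theory of nearby cycles over general bases, whose basic finiteness theorem, due to Orgogozo \cite{Org06}, concerns morphisms of finite type. Our proof uses neither of these two theorems. Hansen and Scholze \cite{HS23} give several characterizations of universal local acyclicity for morphisms of finite presentation.

Two of our techniques are borrowed. The passage from the generic point of a projective line to its closed points by means of global cohomology is Deligne's method \cite{Del77}, also used in \cite{Org06,HS23}. The combination of local uniformization, purity and descent along non-proper covers follows Gabber's proof of his finiteness theorem; Lemma~\ref{lem:descent} is a variant of his oriented cohomological descent \cite[Exps.~XII and XIII]{ILO14}. The counterexamples use the classical ``$D+M$'' construction of commutative algebra.

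\paragraph{Outline.}
Section~\ref{sec:prelim} contains the definitions and the results that we quote. Section~\ref{sec:bertini} proves the Bertini theorem. Section~\ref{sec:main} deduces Theorem~\ref{thm:main}, and Section~\ref{sec:counter} proves Theorem~\ref{thm:counter}. Section~\ref{sec:conclusion} gives a consequence whose statement does not involve cohomology.

\section{Cohomological preliminaries}\label{sec:prelim}

Throughout, $\Lambda=\Z/n$ with $n$ invertible on all schemes considered, and sheaves are \'etale sheaves of $\Lambda$-modules. All functors are derived; thus $g_*$ means $Rg_*$. We regard $D^+(X)$ as a stable $\infty$-category, so that cones and totalizations are functorial. We write $D^{>m}$ for the complexes with no cohomology in degrees $\le m$. A \emph{geometric point} is the spectrum of a separable closure of a residue field. We often omit pullbacks from the notation.

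\begin{definition}
Let $f\colon X\to S$ be a morphism and $K\in D^b(X)$. For a geometric point $x$ of $X$ with image $s$, and a geometric point $t$ of $S_{(s)}$, put
\[
\Phi_{x,t}(K)=\Cone\big(K_x\to \RG(X_{(x)}\times_{S_{(s)}}t,K)\big).
\]
The pair $(f,K)$ is \emph{locally $m$-acyclic} if $\Phi_{x,t}(K)\in D^{>m}$ for all $x$ and $t$. It is \emph{locally acyclic} if this holds for every $m$.
\end{definition}

These conditions are local on $X$ and $S$, and pass to the morphisms $X_{(x)}\to S_{(s)}$.

\begin{lemma}\label{lem:easy}
Let $f\colon X\to S$ be a morphism of Noetherian schemes and $K\in D^b_c(X)$.
\begin{enumerate}
\item The class of affine $S$-schemes $S'$ for which $(f_{S'},K)$ is locally $m$-acyclic is stable under closed subschemes and cofiltered limits.
\item If $S$ is the spectrum of a field, then $(f,K)$ is universally locally acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
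Passing to a closed subscheme of the base creates no new Milnor fibres. A Milnor fibre over a limit is a limit of Milnor fibres, and cohomology turns this limit into a filtered colimit. This gives (1). For (2), we may assume that $X$ is affine and that $K$ is a constructible sheaf. Then $X$ is a limit of affine schemes of finite type over the field, to which $K$ descends. The same limit argument reduces us to \cite[Cor.~2.16]{Del77}.
\end{proof}

Suppose that $S$ is Noetherian, and let $t\to S$ be a geometric point, with base change $t_X\colon X\times_St\to X$. The complex $t_*\Lambda$ is a flat sheaf. We put
\[
C_t=\Cone\big(K\otimes f^*t_*\Lambda\to t_{X*}t_X^*K\big)\in D^+(X).
\]

\begin{lemma}\label{lem:cone}
Let $x$ be a geometric point of $X$ with image $s$. Then $(C_t)_x\in D^{>m}$ if and only if $\Phi_{x,t'}(K)\in D^{>m}$ for every lift $t'$ of $t$ to $S_{(s)}$. Hence $(f,K)$ is locally $m$-acyclic if and only if $C_t\in D^{>m}$ for all $t$.
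\end{lemma}
\begin{proof}
The scheme $\Pi=S_{(s)}\times_St$ is a profinite set of copies of $t$, and its points are the lifts $t'$. Let $g\colon X_{(x)}\times_St\to\Pi$ be the projection. Then $(C_t)_x=\RG(\Pi,\Cone(K_x\to g_*K))$, and the stalks of this cone are the $\Phi_{x,t'}(K)$. On a profinite set, the functor of global sections is exact and faithful.
\end{proof}

We will use the following standard d\'evissage twice.

\begin{lemma}\label{lem:devissage}
Let $Y$ be a Noetherian scheme and $\Theta\colon D^+(Y)\to D^+(\Lambda)$ an exact functor. Suppose that $\Theta(D^{\ge0})\subseteq D^{\ge a}$ for some $a$, and that each $H^q\Theta$ commutes with filtered colimits of sheaves. If every constructible sheaf embeds in a sheaf $G'$ with $\Theta(G')\in D^{>r}$, then $\Theta(D^{\ge 0})\subseteq D^{>r}$.
\end{lemma}
\begin{proof}
We show by induction on $q\le r$ that $H^q\Theta$ vanishes on sheaves. This is clear for $q<a$. For a constructible sheaf $G$, the inductive step follows from the exact sequence $H^{q-1}\Theta(G'/G)\to H^q\Theta(G)\to H^q\Theta(G')$. Every sheaf is a filtered colimit of constructible ones. The case of complexes follows by truncation.
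\end{proof}

Let now $B$ be a Noetherian local ring and $Y$ a $B$-scheme of finite type. Write $i$ for the inclusion of the closed fibre of $Y$, and $j$ for that of its complement. For $F\in D^+(Y)$, put $F^+=j_*j^*F$. Then $i^!F^+=0$, and there is a triangle
\begin{equation}\label{eq:loc}
i_*i^!F\to F\to F^+.
\end{equation}

By an \emph{$h$-cover} of a Noetherian scheme $Z$ we mean a morphism of finite type $Y\to Z$ for which there exist a proper surjection $Z'\to Z$, a finite open cover $Z'=\bigcup U_a$, and $Z$-morphisms $U_a\to Y$. We need the following four results, due to Gabber and, for the first, Fujiwara.

\begin{theorem}\label{thm:gabber}\leavevmode
\begin{enumerate}
\item \emph{(Formal base change.)} The formation of $F^+$, and hence of $i^!F$, commutes with base change from $B$ to its completion $\widehat B$.
\item \emph{(Finiteness.)} The functor $i^!$ preserves $D^b_c$.
\item \emph{(Purity.)} Let $R$ be a strictly Henselian regular local ring, and let $g_1,\dots,g_a$ be part of a regular system of parameters. After a trivialization of $\mu_n$, the cup products of distinct Kummer classes of the $g_b$, taken in increasing order, form a basis of $H^*(\Spec R[1/g_1\cdots g_a],\Lambda)$.
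\item \emph{(Uniformization.)} Let $Z$ be an integral quasi-excellent Noetherian scheme and $E\subsetneq Z$ a closed subset. There is an $h$-cover $Y\to Z$ such that $Y$ is regular and the preimage of $E$ is the support of a strict normal crossings divisor.
\end{enumerate}
\end{theorem}
\begin{proof}
For a Noetherian Henselian pair $(R,I)$, the cohomology of a torsion sheaf on $\Spec R\setminus V(I)$ is unchanged by $I$-adic completion \cite[Cor.~6.6.4]{Fuj95}, \cite[Thm.~6.11]{BM21}. The strict localizations of $Y$ and $Y_{\widehat B}$ at a point of the closed fibre have the same $\m_B$-adic completion, which gives (1). By (1), it suffices to prove (2) when $B$ is complete, hence excellent. It then follows from \cite[Introduction, Th.~1]{ILO14} applied to $j$. Statement (3) is the normal crossings form of absolute purity \cite{Fuj02}, \cite[Exp.~XVI, \S3.1]{ILO14}. Statement (4) is \cite[Exp.~VII, Th.~1.1]{ILO14} combined with \cite[Exp.~II, Th.~3.2.1]{ILO14}.
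\end{proof}

\section{Local cohomology along general sections}\label{sec:bertini}

In this section, $(B,\m,k)$ is a strictly Henselian Noetherian local ring, and $x$ is the closed point of $X=\Spec B$. Let $p$ be the characteristic exponent of $k$. Let $\F\subseteq k$ be the algebraic closure of the prime field; it is infinite and perfect.

For $e\ge0$, put $T_e=T^{1/p^e}$ and $P_e=\Spec B[T_e]$. Let $\rho_e\colon P_e\to P_0=\A^1_X$ be the natural finite flat map. If $p=1$, then $P_e=P_0$ for all $e$.

\begin{definition}
A \emph{section of level $e$} is a morphism $\sigma\colon X\to P_e$ given by $T_e=\psi$, where $\psi\in B$ has residue $c\in\F$. We identify $c$ with the point $\sigma(x)$. A property holds for \emph{almost all sections} if there is an $e_0$ such that, for every $e\ge e_0$, there is a finite set $\Sigma_e\subseteq\F$ such that the property holds for every section of level $e$ with $c\notin\Sigma_e$.
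\end{definition}

This notion is stable under finite conjunctions. For $\sigma$ of level $e$ and $F\in D^+(P_e)$, put
\[
Q_\sigma(F)=\RG_x(X,\sigma^*F^+).
\]
By \eqref{eq:loc}, there is a triangle
\begin{equation}\label{eq:Q}
(i^!F)_c\to\RG_x(X,\sigma^*F)\to Q_\sigma(F).
\end{equation}
Thus $Q_\sigma(F)$ measures the failure of local cohomology to commute with restriction to $\sigma$. The aim of this section is to prove the following.

\begin{theorem}\label{thm:bertini}
Let $F\in D^b_c(\A^1_X)$ and $r\in\Z$. Then $Q_\sigma(\rho_e^*F)\in D^{>r}$ for almost all sections $\sigma$, where $e$ denotes the level of $\sigma$.
\end{theorem}

By Theorem~\ref{thm:gabber}(1), applied to $P_e$ and to $X$, the complex $Q_\sigma(\rho_e^*F)$ does not change when $B$ is completed. We therefore \emph{assume that $B$ is complete} for the rest of this section.

\subsection{Adjoining all roots of the coordinate}

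Let $\xi_e$ be the generic point of the closed fibre of $P_e$. Put $B_e=\cO_{P_e,\xi_e}$ and $B_\infty=\varinjlim B_e$. We will apply uniformization over $B_\infty$, for which we need the next lemma.

\begin{lemma}\label{lem:excellent}
The local ring $B_\infty$ is Noetherian and quasi-excellent, and it is faithfully flat over each $B_e$.
\end{lemma}
\begin{proof}
If $p=1$, then $B_\infty$ is essentially of finite type over $B$. Assume $p>1$. The maps $B_e\to B_{e+1}$ are flat and local, and $\m$ generates all the maximal ideals. Hence $B_\infty$ is Noetherian and faithfully flat over each $B_e$ \cite[$0_{\mathrm{III}}$, 10.3.1.3]{EGA}. By \cite[Thms.~75 and 76]{Mat80}, it remains to show that $B_\infty\to\widehat B_\infty$ is regular. Let $\fQ$ be a prime of $\widehat B_\infty$, with residue field $\kappa$, lying over $\q\subseteq B_\infty$. We must show that $(\widehat B_\infty/\q\widehat B_\infty)_\fQ$ is geometrically regular over $\kappa(\q)$.

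\emph{Suppose that $\kappa$ has characteristic $p$.} Recall that a local homomorphism of Noetherian local rings is flat with geometrically regular closed fibre if and only if it is formally smooth, if and only if its first Andr\'e--Quillen homology with coefficients in the residue field of the target vanishes \cite[Ch.~2]{MR10}. If moreover the source is quasi-excellent, then such a homomorphism is regular \cite{And74}.

The map $B\to\widehat B_\infty$ is flat, and its closed fibre $k(T^{1/p^\infty})$ is separable over $k$. It is therefore regular, so that $H_1(B,\widehat B_\infty,\kappa)=0$. The module $\Omega_{B_\infty/B}$ is generated by the elements $dT_e=pT_{e+1}^{p-1}dT_{e+1}$, so that $\Omega_{B_\infty/B}\otimes\kappa=0$. The Jacobi--Zariski sequence
\[
H_1(B,\widehat B_\infty,\kappa)\to H_1(B_\infty,\widehat B_\infty,\kappa)\to\Omega_{B_\infty/B}\otimes\kappa
\]
shows that the middle term vanishes, as required.

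\emph{Suppose that $\kappa$ has characteristic $0$.} Then it suffices to prove regularity. Choose $e$ such that $\q$ is generated by $\q_e=\q\cap B_e$, and put $\p=\fQ\cap\widehat B_e$. The local homomorphism
\[
(\widehat B_e/\q_e\widehat B_e)_\p\to(\widehat B_\infty/\q\widehat B_\infty)_\fQ
\]
is flat, and its source is regular because $B_e$ is excellent. So it suffices to show that its closed fibre $(\widehat B_\infty/\p\widehat B_\infty)_\fQ$ is regular.

Choose a Cohen ring $W$ of $k$ and a map $W\to B$ inducing the identity of $k$. Let $W_e$ and $W_\infty$ be the completions of $W[T_e]_{(p)}$ and $W[T^{1/p^\infty}]_{(p)}$. They are discrete valuation rings with uniformizer $p$, and they map compatibly to $\widehat B_e$ and $\widehat B_\infty$, inducing isomorphisms of residue fields. In the complete local domain $R=\widehat B_e/\p$, extend $p$ to a system of parameters $p,z_1,\dots,z_d$. Then $R$ is finite over its subring $W_e[[z]]=W_e[[z_1,\dots,z_d]]$, and
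\[
\widehat B_\infty/\p\widehat B_\infty\cong R\otimes_{W_e[[z]]}W_\infty[[z]].
\]
Indeed, both sides are $(p,z)$-adically complete, and modulo $(p,z)^N$ both are equal to $R/(p,z)^N\otimes_{W_e}W_\infty$. Since $\Frac R$ has characteristic $0$, the ring $R$ becomes \'etale over $W_e[[z]]$ after inverting some nonzero $\delta\in W_e[[z]]$. As $\fQ$ lies over the zero ideal of $R$, it does not contain $\delta$. Hence $(\widehat B_\infty/\p\widehat B_\infty)_\fQ$ is a local ring of an \'etale $W_\infty[[z]]$-algebra, and is regular.
\end{proof}

\subsection{Transversal covers}

Let $Y$ be a scheme of finite type over some $P_{e_0}$. For $e\ge e_0$, let $Y_e$ be its base change to $P_e$. For a section $\sigma$ of level $e$, given by $T_e=\psi$, let $Y_\sigma=V(T_e-\psi)\subseteq Y_e$. The closed fibre of $Y_\sigma$ is the fibre $Y_c$ of $Y_e$ over the point $c$.

\begin{definition}
The scheme $Y$ is \emph{transversal} to $\sigma$ if, at every $y\in Y_c$, one of the following holds:
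\begin{enumerate}
\item $\m\cO_{Y_e,y}=0$;
\item $\cO_{Y_e,y}$ is regular, and there are $g_1,\dots,g_a$ such that $g_1,\dots,g_a,T_e-\psi$ is part of a regular system of parameters and the radical of $\m\cO_{Y_e,y}$ is $(g_1\cdots g_a)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:cover}
Let $Z$ be of finite type over $P_{e_0}$. There exist $e_1\ge e_0$, an open neighbourhood $U$ of $\xi_{e_1}$ in $P_{e_1}$, and an $h$-cover $Y\to Z\times_{P_{e_0}}U$ such that $Y$ is transversal to almost all sections.
\end{proposition}
\begin{proof}
Put $Z_\infty=Z\times_{P_{e_0}}\Spec B_\infty$. By Lemma~\ref{lem:excellent}, Theorem~\ref{thm:gabber}(4) applies to each reduced irreducible component of $Z_\infty$ not contained in the closed fibre, with $E$ its closed fibre. The other reduced components are killed by $\m$. After a Zariski refinement, we obtain an $h$-cover $Y_\infty\to Z_\infty$ whose source is a finite disjoint union of affine schemes of two kinds. Those of the first kind are killed by $\m$. Those of the second kind carry functions $g_1,\dots,g_a$ such that:
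\begin{enumerate}
\item[(a)] $\m\cO\subseteq(g_1\cdots g_a)$, and some power of $g_1\cdots g_a$ lies in $\m\cO$;
\item[(b)] for each nonempty $J\subseteq\{1,\dots,a\}$, at every point of $E_J=V(g_b:b\in J)$, the scheme $E_J$ is regular and $(g_b)_{b\in J}$ is a regular sequence.
\end{enumerate}
The scheme $\Spec B_\infty$ is the limit of the affine open neighbourhoods of the points $\xi_e$. By \cite[IV, \S8]{EGA}, the cover descends to an $h$-cover $Y\to Z\times_{P_{e_0}}U$, with $U$ as in the statement. We may also descend its decomposition, the functions $g_b$, the vanishing of $\m$ on the pieces of the first kind, and the relations (a).

Pieces of the first kind are transversal to every section. So we may assume that $Y$ is a single piece of the second kind. Fix $e\ge e_1$ and a nonempty $J$. By (a), the subscheme $E_{J,e}\subseteq Y_e$ is of finite type over $\A^1_k=\Spec k[T_e]$. The points of $E_{J,e}$ at which the two conditions in (b) hold form an open subset. It contains the fibre over $\xi_e$, by faithfully flat descent along $B_e\to B_\infty$. The image of its complement in $\A^1_k$ is constructible and misses the generic point, so it is finite. Hence (b) holds at level $e$ above all but finitely many points of $\A^1_k$.

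We claim that, for all but finitely many $c\in\F$ and every $y\in E_{J,e}$ above $c$, the element $T_e-c$ does not lie in the square of the maximal ideal $\m_y$ of $\cO_y=\cO_{E_{J,e},y}$. If $p=1$, this follows from generic smoothness. If $p>1$, put $w=T_{e+1}-c^{1/p}$. The local ring of $E_{J,e+1}$ at the unique point above $y$ is
\[
\cO_y[w]/\big(w^p-(T_e-c)\big),
\]
and it has the same dimension as $\cO_y$. If $T_e-c\in\m_y^2$, then its embedding dimension exceeds that of $\cO_y$, so it is not regular. By the previous paragraph at level $e+1$, this happens for only finitely many $c$. The claim follows.

Now let $\sigma$ be a section of level $e$ such that $c$ avoids these finitely many exceptions, for every $J$. Let $y\in Y_c$ and put $J=\{b:g_b(y)=0\}$, which is nonempty by (a). By (b), the ring $\cO_{Y_e,y}$ is regular and $(g_b)_{b\in J}$ is part of a regular system of parameters. The image of $T_e-\psi$ in the quotient $\cO_y$ is $T_e-c\in\m_y\setminus\m_y^2$, so $T_e-\psi$ can be added to these parameters. Together with (a), this is transversality.
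\end{proof}

\subsection{Descent}

For $Y$ of finite type over $P_{e_0}$ and $\sigma$ of level $e\ge e_0$, put
\[
Q_\sigma[Y]=\RG_{Y_c}\big(Y_\sigma,(\Lambda_{Y_e})^+|_{Y_\sigma}\big)\in D^{\ge0}(\Lambda).
\]
This is a contravariant functor of $Y$.

\begin{lemma}\label{lem:descent}\leavevmode
\begin{enumerate}
\item If $\pi\colon Y_e\to P_e$ is finite, then $Q_\sigma[Y]=Q_\sigma(\pi_*\Lambda)$.
\item If $Y\to Z$ is an $h$-cover with \v Cech nerve $Y^{(\bullet)}$, then $Q_\sigma[Z]=\operatorname{Tot}Q_\sigma[Y^{(\bullet)}]$.
\item If $Y$ is transversal to $\sigma$, then $Q_\sigma[Y]=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $e=e_0$. For $F\in D^+(Y)$, put $Q(Y,F)=\RG_{Y_c}(Y_\sigma,F^+|_{Y_\sigma})$. If $\pi\colon Y\to Z$ is proper, then $(\pi_*F)^+=\pi_*(F^+)$, and proper base change gives $Q(Y,F)=Q(Z,\pi_*F)$. This proves (1).

Suppose that $\pi$ is also surjective, and let $\pi_a\colon Y^{(a)}\to Z$ be the projections. By proper cohomological descent, $\Lambda_Z=\operatorname{Tot}\pi_{\bullet*}\Lambda$. The functor $Q(Z,-)$ is exact and preserves $D^{\ge0}$, so it commutes with totalizations of objects of $D^{\ge0}$. This proves (2) for proper surjections. It also holds for finite Zariski covers, because for $Z'\subseteq Z$ open, $Q_\sigma[Z']$ is the cohomology over $Z'_c$ of a fixed complex on $Z_c$. Now the morphisms along which a functor satisfies \v Cech descent after every base change are stable under composition, and include every morphism refined by one of them. So (2) holds for all $h$-covers.

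For (3), it suffices to show that the natural map $(\Lambda_Y)^+|_{Y_\sigma}\to(\Lambda_{Y_\sigma})^+$ is an isomorphism, since the target has no cohomology with support in $Y_c$. This is clear outside $Y_c$. At a point of $Y_c$ of the first type, both sides vanish. At a point of the second type, $g_1,\dots,g_a$ is part of a regular system of parameters on both $Y$ and $Y_\sigma$. By Theorem~\ref{thm:gabber}(3), the map on the cohomology of the stalks then sends a basis to a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bertini}]
We first prove the following by induction on $r$: for every $Z$ of finite type over any $P_{e_0}$, we have $Q_\sigma[Z]\in D^{>r}$ for almost all $\sigma$. This is clear for $r<0$. For the inductive step, choose $U$ and $Y$ as in Proposition~\ref{prop:cover}. Almost all sections factor through the preimage of $U$. For these, Lemma~\ref{lem:descent}(2) gives a first quadrant spectral sequence
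\[
E_1^{a,q}=H^qQ_\sigma[Y^{(a)}]\ \Longrightarrow\ H^{a+q}Q_\sigma[Z].
\]
Consider the finitely many terms with $a+q\le r$. Those with $a=0$ vanish for almost all $\sigma$ by Lemma~\ref{lem:descent}(3). The others have $q\le r-1$, and vanish for almost all $\sigma$ by induction. This proves the assertion.

By Lemma~\ref{lem:descent}(1), the theorem follows for $F=\pi_*\Lambda$ with $\pi\colon Z\to P_0$ finite. Every constructible sheaf $F$ embeds in a sheaf $\pi_*\Lambda$ of this form, with constructible quotient $F'$ \cite[Exp.~IX, Prop.~2.14]{SGA4}. The exact sequence
\[
H^{r-1}Q_\sigma(\rho_e^*F')\to H^rQ_\sigma(\rho_e^*F)\to H^rQ_\sigma(\rho_e^*\pi_*\Lambda)
\]
and a second induction on $r$ give the theorem for constructible sheaves. An object of $D^b_c$ is a finite extension of shifts of these.
\end{proof}

\section{Base change for locally acyclic morphisms}\label{sec:main}

We can now prove the main theorem, which we recall.

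\begin{mainagain}
Let $f\colon X\to S$ be a morphism of locally Noetherian schemes, let $n$ be invertible on $S$, let $K\in D^b_c(X,\Z/n)$, and let $m\in\Z$. If $(f,K)$ is locally $m$-acyclic, then it remains so after every base change $S'\to S$.
\end{mainagain}

\paragraph{Proof outline.}
We first reduce to the case where $n$ is prime. Let $M$ be a complex of $\Z/n$-modules. From the exact sequences
\[
0\to H^q(M)/\ell\to H^q(M\otimes_\Z\F_\ell)\to H^{q+1}(M)[\ell]\to0
\]
we see that $M\in D^{>m}$ if and only if $M\otimes_\Z\F_\ell\in D^{>m-1}$ for every prime $\ell\mid n$. The functor $\Phi_{x,t}$ commutes with $-\otimes_\Z\F_\ell$, and $K\otimes_\Z\F_\ell$ lies in $D^b_c(X,\F_\ell)$. So we may assume that $\Lambda=\F_\ell$.

We may also assume that $X$, $S$ and $S'$ are affine. Then $S'$ is a cofiltered limit of closed subschemes of affine spaces over $S$. By Lemma~\ref{lem:easy}(1), it suffices to treat $S'=\A^d_S$. Since $\A^1_X\to\A^1_S$ is again a morphism of Noetherian schemes, induction on $d$ reduces the theorem to the case $S'=\PP^1_S$, which is Proposition~\ref{prop:line} below. We obtain it from a vanishing statement for local cohomology along a fibre of $\PP^1_X\to X$. This is proved first at the generic point of the fibre (Proposition~\ref{prop:generic}), and then everywhere (Proposition~\ref{prop:everywhere}).

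\subsection{Vanishing of local cohomology}

\begin{quote}
\textbf{Assumption.} In this subsection, $\Lambda=\F_\ell$, and $f\colon X=\Spec B\to S=\Spec A$ is a local morphism of strictly local Noetherian schemes, with closed points $x$ and $s$. We fix $K\in D^b_c(X)$ such that $(f,K)$ is locally $m$-acyclic.
\end{quote}

The hypothesis of local acyclicity is used only through the next lemma.

\begin{lemma}\label{lem:base}
For every $G\in D^{\ge0}(S)$, we have $\RG_x(X,K\otimes f^*G^+)\in D^{>m+1}$.
\end{lemma}
\begin{proof}
Let $j\colon S\setminus\{s\}\to S$ be the inclusion. We apply Lemma~\ref{lem:devissage} to $\Theta=\RG_x(X,K\otimes f^*j_*(-))$. Every constructible sheaf on $S\setminus\{s\}$ embeds in a finite sum of sheaves $t_*\Lambda$, with $t$ a geometric point of $S\setminus\{s\}$. For such a point, $t_X$ factors through $X\setminus\{x\}$, so that $\RG_x(X,t_{X*}t_X^*K)=0$. Hence $\Theta(t_*\Lambda)=\RG_x(X,C_t)[-1]$, which lies in $D^{>m+1}$ by Lemma~\ref{lem:cone}.
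\end{proof}

Let $Y$ be an $S$-scheme of finite type and $H\in D^+(Y)$. Write $K\boxtimes H$ for the tensor product of the pullbacks of $K$ and $H$ to $X\times_SY$, and write $i_x$ for the inclusion of $x\times_SY$. We put
\[
L(H)=i_x^!(K\boxtimes H^+),
\]
where $H^+$ is formed with respect to the closed fibre of $Y\to S$.

\begin{proposition}\label{prop:generic}
For every $H\in D^{\ge0}(\A^1_S)$, the stalk of $L(H)$ at the geometric generic point of $\A^1_x$ lies in $D^{>m+1}$.
\end{proposition}
\begin{proof}
Let $\Theta(H)$ be this stalk; we apply Lemma~\ref{lem:devissage} to $\Theta$. Let $H$ be a constructible sheaf. We use the notation of Section~\ref{sec:bertini} over both $A$ and $B$, which have the same $p$ and $\F$. Put $H_e=\rho_e^*H$. Then $H$ embeds in $\rho_{e*}H_e$. Since $\rho_e$ is finite, we have $L(\rho_{e*}H_e)=\rho_{e*}L(H_e)$. It therefore suffices to find one $e$ for which the generic stalk of $L(H_e)$ lies in $D^{>m+1}$.

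A sheaf on $\A^1_x$ whose stalks vanish at infinitely many closed points has zero generic stalk. Indeed, a section over a connected \'etale $\A^1_x$-scheme has closed support, so if its generic germ is nonzero then all its germs are nonzero. Thus it suffices to find an $e$ such that
\begin{equation}\label{eq:goal}
L(H_e)_c\in D^{>m+1}\quad\text{for infinitely many }c\in\F.
\end{equation}

Choose $a$ with $K\in D^{\ge a}$, and put $r=\max(m,m+1-a)$. Apply Theorem~\ref{thm:bertini} to $H$ over $A$ and to $K\boxtimes H$ over $B$, and fix a level $e$ large enough for both. Let $i_s$ be the inclusion of the closed fibre of $\Spec A[T_e]$. The complex $N=i_s^!H_e$ lies in $D^b_c$ by Theorem~\ref{thm:gabber}(2).

For $c\in\F$, choose a lift $\psi\in A$. Write $\sigma$ both for the section $T_e=\psi$ over $S$ and for its base change to $X$. For all but finitely many $c$, the cohomology sheaves of $N$ are locally constant near $c$, and
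\begin{equation}\label{eq:two}
Q_\sigma(H_e)\in D^{>r},\qquad Q_\sigma(K\boxtimes H_e)\in D^{>r}.
\end{equation}
We prove \eqref{eq:goal} for every such $c$. The triangle \eqref{eq:Q} for $F=K\boxtimes H_e^+$ reads
\begin{equation}\label{eq:tri}
L(H_e)_c\to\RG_x(X,K\otimes f^*\sigma^*H_e^+)\to Q_\sigma(K\boxtimes H_e^+).
\end{equation}

\emph{The middle term lies in $D^{>m+1}$.} Put $G=\sigma^*H_e^+\in D^{\ge0}(S)$. The fibre of $G\to G^+$ is supported at $s$, with stalk $\RG_s(S,G)=Q_\sigma(H_e)\in D^{>r}$. The functor $\RG_x(X,K\otimes f^*(-))$ sends this fibre into $D^{>r+a}\subseteq D^{>m+1}$. It sends $G^+$ into $D^{>m+1}$ by Lemma~\ref{lem:base}. So it sends $G$ into $D^{>m+1}$.

\emph{The last term lies in $D^{>m}$.} By \eqref{eq:two} and the triangle $i_{s*}N\to H_e\to H_e^+$, it suffices to show that $Q_\sigma(K\boxtimes i_{s*}N)=0$. The functor $Q_\sigma$ factors through restriction to the strict localization of $\Spec B[T_e]$ at $c$. There, by the choice of $c$, the complex $K\boxtimes i_{s*}N$ is a finite extension of shifts of the pullback of $F_0=K\otimes f^*s_*\Lambda\in D^b(X)$. By smooth base change, $(-)^+$ commutes with pullback from $X$ to $\Spec B[T_e]$. So $Q_\sigma$ sends the pullback of $F_0$ to $\RG_x(X,F_0^+)=0$.

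These two bounds and \eqref{eq:tri} give \eqref{eq:goal}.
\end{proof}

\begin{proposition}\label{prop:everywhere}
For every $H\in D^{\ge0}(\PP^1_S)$, we have $L(H)\in D^{>m+1}(\PP^1_x)$.
\end{proposition}
\begin{proof}
Let $\pi\colon\PP^1_S\to S$ be the projection. By proper base change and the projection formula,
\[
\RG(\PP^1_x,L(H))=\RG_x\big(X,K\otimes f^*\pi_*(H^+)\big)=\RG_x\big(X,K\otimes f^*(\pi_*H)^+\big).
\]
This lies in $D^{>m+1}$ by Lemma~\ref{lem:base}. Suppose that the lowest nonzero cohomology sheaf $\cH^q$ of $L(H)$ has degree $q\le m+1$. Then $\Gamma(\PP^1_x,\cH^q)=H^q(\PP^1_x,L(H))=0$. On the other hand, $\cH^q$ has zero generic stalk by Proposition~\ref{prop:generic}. So it is a direct sum of sheaves supported at closed points, whose residue fields are separably closed. A nonzero sheaf of this form has a nonzero global section, a contradiction.
\end{proof}

\subsection{From local cohomology to Milnor fibres}

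\begin{proposition}\label{prop:line}
Let $f\colon X\to S$ be a morphism of Noetherian schemes and $K\in D^b_c(X,\F_\ell)$. If $(f,K)$ is locally $m$-acyclic, then so is its base change to $\PP^1_S$.
\end{proposition}
\begin{proof}
Let $t$ be a geometric point of $\PP^1_S$, and let $C=C_t\in D^+(\PP^1_X)$ be the associated complex. By Lemma~\ref{lem:cone}, we must show that $C\in D^{>m}$.

Let $x$ be a geometric point of $X$ with image $s$, and let $s_0\in S$ be the point underlying $s$. We claim that, after pulling back to $\PP^1_{X_{(x)}}$,
\begin{equation}\label{eq:costalk}
i_x^!C\in D^{>m}.
\end{equation}
Suppose first that $t$ does not lie over $s_0$. Then $t\times_SS_{(s)}\to\PP^1_{S_{(s)}}$ factors through the complement of the closed fibre. So the pullback $H$ of the sheaf $t_*\Lambda$ to $\PP^1_{S_{(s)}}$ satisfies $H=H^+$, and $i_x^!$ kills the second term of the cone defining $C$. Hence $i_x^!C=L(H)[1]$, and the claim follows from Proposition~\ref{prop:everywhere} applied to $X_{(x)}\to S_{(s)}$.

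Suppose now that $t$ lies over $s_0$. We use Lemma~\ref{lem:cone} to show that all stalks of $C$ on $\PP^1_{X_{(x)}}$ vanish. At a point over a proper generization of $s_0$, the point $t$ has no lifts. At a point over $s_0$, the Milnor fibres given by the lifts of $t$ are Milnor fibres of the base change of $X\times_Ss_0\to s_0$ to $\PP^1_{s_0}$, and Lemma~\ref{lem:easy}(2) applies. This proves \eqref{eq:costalk}.

Finally, suppose that the lowest nonzero cohomology sheaf $\cH^q(C)$ has degree $q\le m$. Choose a nonzero section $\alpha$ of it over some \'etale $\PP^1_X$-scheme. Among the points in the image of the support of $\alpha$ in $X$, choose one whose local ring has minimal dimension, and let $x$ be a geometric point over it. After pullback to $X_{(x)}$, the section $\alpha$ is nonzero and is supported on the fibre over $x$. It thus gives a nonzero section of $\cH^0(i_x^!\cH^q(C))=\cH^q(i_x^!C)$, contradicting \eqref{eq:costalk}.
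\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Non-Noetherian counterexamples}\label{sec:counter}

In this section we prove Theorem~\ref{thm:counter}. We fix an algebraically closed field $k$ and an integer $n$ invertible in $k$. Both examples are obtained by shrinking a residue field.

\begin{construction}\label{con:pinch}
Let $V$ be a strictly Henselian discrete valuation ring containing $k$, with uniformizer $z$ and residue field $\kappa$. Put $V'=k+zV\subseteq V$. This is a local ring with residue field $k$. It is strictly Henselian, because Hensel's lemma holds in $V$ and any element of $V$ with residue in $k$ lies in $V'$. Since $V'[1/z]=\Frac V$ and $(zV)^2\subseteq zV'$, its only primes are $0$ and $zV$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(1)]
Take $V=\kappa[[z]]$ with $\kappa\supsetneq k$ algebraically closed, and let $f$ be the map $\Spec V\to\Spec V'$. Every Milnor fibre of $f$ is the spectrum of a separably closed field, so $f$ is locally acyclic.

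Now base change along $f$ itself. Choose $u\in\kappa\setminus k$ and put $\delta=u\otimes1-1\otimes u\in V\otimes_{V'}V$. Since $zu\in V'$, we have $z\delta=0$. The closed fibre is the spectrum of the domain $\kappa\otimes_k\kappa$, in which $\delta\ne0$. In the local ring of $V\otimes_{V'}V$ at the generic point of this fibre, $\delta$ is a unit, so $z=0$. The Milnor fibre at this point over the generic point of the base is therefore empty.
\end{proof}

For the second example, we attach a Milnor fibre over $V'$ to a smooth family over a surface, along a subscheme with the same cohomology.

\begin{construction}
Let $A=k[[y,z]]$ and $S=\Spec A$. Let $\kappa$ be a separable closure of $k(T)$, and let $R_0$ be the strict Henselization of $A[T]$ at the prime $(y,z)$, with residue field $\kappa$. Put
\[
V=R_0/(y-Tz).
\]
Then $\Spec V$ is the strict localization of the blow-up of $S$ at the generic point of the exceptional curve. In particular, $V$ is as in Construction~\ref{con:pinch}, and $\Frac V$ is separable algebraic over $\Frac A$. The map $A\to V$ factors through $V'$.

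Let $R_1$ be the strict Henselization of $V'[T]$ at the prime generated by $zV$, again with residue field $\kappa$. The map $V'[T]\to V$ with $T\mapsto y/z$ extends to a local homomorphism $R_1\to V$ inducing the identity of $\kappa$. It is surjective, because its image contains $zV$. Put
\[
X=\Spec(R_0\times_VR_1).
\]
This $S$-scheme is the union of the closed subschemes $X_0=\Spec R_0$ and $X_1=\Spec R_1$, whose intersection is $X_{01}=\Spec V$. Let $x$ be their common closed point.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(2)]
There is an exact sequence $0\to N\to\Lambda_X\to\Lambda_{X_0}\to0$, where $N$ is the kernel of $\Lambda_{X_1}\to\Lambda_{X_{01}}$. Smooth morphisms are locally acyclic \cite[Exp.~XV, Th.~2.1]{SGA4}, so $\Lambda_{X_0}$ is locally acyclic over $S$. We show that the same holds for $N$, which we regard as a sheaf on $X_1$.

Every point of $X_1$ other than $x$ lies over the generic point of $\Spec V'$, and hence over the generic point of $S$. At such a point there is nothing to check. At $x$ we have $N_x=0$, and $N$ vanishes on all fibres over non-generic points of $S$. It remains to show that $\RG(X_1\times_St,N)=0$ for the geometric generic point $t$ of $S$. The scheme $\Pi=\Spec V'\times_St$ is a profinite set of geometric generic points of $\Spec V'$. Over each of them, the fibre of $X_1$ is a Milnor fibre of the smooth morphism $\A^1_{V'}\to\Spec V'$, and the fibre of $X_{01}$ is a single geometric point. Both have cohomology $\Lambda$. So the direct image of $N$ on $\Pi$ has zero stalks, which gives the required vanishing. Thus $X\to S$ is locally acyclic.

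Now base change to $S'=\Spec V$. Let $x'$ be a geometric point of $X\times_SS'$ over the generic point of the closed subscheme $\Spec(\kappa\otimes_k\kappa)$. Let $M$ be the Milnor fibre at $x'$ over the generic point of $S'$. Since $S'$ is a strict localization of the blow-up, $M$ is also a Milnor fibre of the base change to the blow-up. It is the union of the closed subsets $M_0$ and $M_1$ lying over $X_0$ and $X_1$.

The closed subschemes $X_0\times_SS'$ and $X_1\times_{\Spec V'}S'$ of $X\times_SS'$ both contain $x'$ and are flat over $S'$. Hence $M_0$ and $M_1$ are nonempty. On $X_{01}\times_SS'=\Spec(V\otimes_AV)$, the function $\delta=T\otimes1-1\otimes T$ satisfies $z\delta=y\otimes 1-1\otimes y=0$, and it is a unit at $x'$. So $z$ vanishes on $X_{01}\times_SS'$ near $x'$, and $M_0\cap M_1=\emptyset$. Therefore $M$ is disconnected.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

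Theorems~\ref{thm:main} and~\ref{thm:counter} answer Artin's question for morphisms that are not assumed to be of finite type: the answer is positive when the source and the base are both locally Noetherian, and negative in general when only one of them is. Because Theorem~\ref{thm:main} holds in each range of degrees, its first two cases have a purely geometric meaning.

\begin{corollary}\label{cor:geometric}
Let $f\colon X\to S$ be a morphism of locally Noetherian schemes. If all Milnor fibres of $f$ are nonempty (respectively, nonempty and connected), then the same holds for every base change of $f$. In particular, if all the maps $X_{(x)}\to S_{(s)}$ are surjective, then $f$ is universally generizing.
\end{corollary}
\begin{proof}
The statement is local on $S$, so we may assume that some prime $\ell$ is invertible on $S$. The two conditions say that $(f,\F_\ell)$ is locally $(-1)$-acyclic and locally $0$-acyclic, respectively, and Theorem~\ref{thm:main} applies. A morphism which is surjective on all strict localizations is generizing.
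\end{proof}

\begin{remark}
By Theorem~\ref{thm:counter}, the corollary fails for non-Noetherian schemes. Theorem~\ref{thm:main} concerns abelian coefficients only. We do not know whether the non-abelian notion of local $1$-asphericity of \cite[Exp.~XV]{SGA4}, for groups of invertible order, is also preserved by base change for arbitrary morphisms of Noetherian schemes.
\end{remark}

\end{document}
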